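\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repthm}{\repthmname}
\newcommand{\repthmname}{}
\newenvironment{restate}[2][Theorem]
  {\renewcommand{\repthmname}{#1~\ref*{#2}}\begin{repthm}}{\end{repthm}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\newcommand{\F}{\mathcal F}

\newcommand{\mainstatement}{%
Let a finite $p$-group $P$ act smoothly on a closed $n$-manifold $M$, with smallest orbit of size $p^s$. Let $D$ be a $P$-equivariant elliptic operator over $M$, and put
\[ v=v_p(\ind D),\qquad d=\lceil n/2\rceil,\qquad \nu=2v+\mu(d). \]
Assume in (a)--(d) that $p$ is odd.
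\begin{enumerate}[label=(\alph*)]
\item We have $s\le 2v+f(d)$. If $n<2(p-1)$, then $p^s$ divides $(\ind D)^2$.
\item If $n=2(p-1)$, $M$ is connected, and $W$ is a complex vector bundle equivariant for the image of $P$ in $\mathrm{Diff}(M)$, then $p^s$ divides $\bigl(\ind(D\otimes W)-\rk W\cdot\ind D\bigr)^2$.
\item If $\nu\ge1$, then $s\le\nu\,(8\log_2\nu+17)$.
\item If $v=0$ and $d<2(p-1)$, then $s\le2$.
\item For every prime $p$, including $p=2$, we have $s\le 2v+n(n+1)/(p-1)$.
\end{enumerate}}

\title{Orbits of $p$-Groups and Index Divisibilities in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a finite $p$-group act on a closed $n$-manifold with smallest orbit of size $p^s$, and let $v$ be the $p$-adic valuation of the index of an equivariant elliptic operator. We show that $s-2v$ is bounded above in terms of $n$ alone, and that $s\le 2v$ when $p$ is odd and $n<2(p-1)$. Both the coefficient $2$ and this range are optimal. For odd $p$ we also bound $s$ in every dimension, optimally up to a logarithmic factor.

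As consequences, we obtain nearly optimal Jordan bounds for odd $p$-groups acting on rationally connected varieties, and we show that a closed connected manifold with a non-zero Pontryagin number has a Jordan diffeomorphism group.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

When a finite $p$-group acts on a finite set, the size of the smallest orbit divides the cardinality of the set. One may ask how much of this survives when the set is replaced by a closed manifold, and its cardinality by the index of an equivariant elliptic operator. Gettig \cite[Theorem 3.1]{Get} showed that for odd $p$, in dimensions $n<2(p-1)$, the absence of stationary points forces the index to be divisible by $p$. The same theorem gives a congruence for twisted indices when $n=2(p-1)$. We remove the restriction on the dimension and treat orbits of every size.

Write $v_p$ for the $p$-adic valuation, with $v_p(0)=\infty$, and put
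\[ c(d)=\Bigl\lfloor\frac d{p-1}\Bigr\rfloor,\qquad \mu(d)=c(d)+v_p\bigl(c(d)!\bigr),\qquad f(d)=2\sum_{j=1}^dc(j). \]
Thus $\mu(d)$ is the exponent of $p$ in Minkowski's bound for finite subgroups of $GL_d(\mathbb Z)$, and $c(d)\le\mu(d)\le\frac32c(d)$ for odd $p$. Our main theorem is the following.

\begin{restate}{thm:main}
\mainstatement
\end{restate}

Gettig's theorem is what (a) and (b) say modulo $p$ when $s\ge1$. The next result measures how close these bounds are to the truth.

\begin{restate}{thm:sharp}
Let $p$ be odd and $c,v\ge0$. There is an example as in Theorem \ref{thm:main} with $v_p(\ind D)=v$ and $s\ge 2v+2c+v_p(c!)$ in every even dimension $n\ge2c(p-1)+2$. If $v=0$, there is also one in dimension $2c(p-1)$.
\end{restate}

So the coefficient of $v$ in (a) and (e) cannot be lowered, the square in (a) cannot be removed, and (d) is sharp. It also follows that in every even dimension $n\ge2$, and for every $v$, some example has $s\ge\nu/2$. Hence (c) is optimal up to a factor $O(\log 2\nu)$, uniformly in $p$, $n$ and $v$.

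We expect the exact bound for odd $p$ to be $s\le2v+c(d)+\mu(d)$. Theorem \ref{thm:main} proves this for all $v$ when $n\le2(p-1)$, and for $v=0$ when $d<2(p-1)$. We have not been able to prove it in general.

The closest earlier results beyond Gettig's range are algebraic. For an \emph{abelian} $p$-group acting on a smooth projective $d$-fold $X$, Koll\'ar and Zhuang \cite[Proposition 8]{KZ} proved $s\le v_p(\chi(X,\mathcal O_X))+d/(p-1)$, extending the fixed point theorems of Haution \cite{H1}; see also tom Dieck \cite{tD}. For arbitrary $p$-groups, Haution \cite{H2} recently showed that if $X$ has a Chern number not divisible by $p^{a+1}$, then the group acts through a subgroup of $GL_{p^ad}$. For rationally connected $X$ one can take $a=c(d)$. This yields an abelian subgroup of index $p^m$, with a bound on $m$ that is exponential in $c(d)$. We make it nearly linear.

\begin{restate}[Corollary]{cor:bir}
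Let $p$ be odd, let $X$ be a rationally connected complex variety of dimension $d\ge p-1$, and put $\mu=\mu(d)$. Every finite $p$-subgroup of $\mathrm{Bir}(X)$ has an abelian subgroup of index at most $p^{8\mu\log_2(4\mu)}$, and of index at most $p$ if $d<2(p-1)$. For suitable $X$, no bound smaller than $p^\mu$ holds.
\end{restate}

This applies in particular to the Cremona groups, for which a non-explicit bound is due to Prokhorov--Shramov and Birkar \cite{PS,Bir}.

A group is \emph{Jordan} if its finite subgroups have abelian subgroups of bounded index. Ghys conjectured this for the diffeomorphism group of every closed manifold. The conjecture fails for $T^2\times S^2$ \cite{CPS}, but holds when the Euler characteristic is non-zero \cite{Mun} and for $4$-manifolds of non-zero signature \cite{MS}.

\begin{restate}[Corollary]{cor:jordan}
If a closed connected oriented manifold $M$ has a non-zero Pontryagin number, then $\mathrm{Diff}(M)$ is Jordan.
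\end{restate}

Several ingredients are borrowed. Lemma \ref{lem:lef} and the induction over central elements come from \cite{Get}. Lemma \ref{lem:refl} is a smooth form of destackification \cite{Ber}, combined with Kawamata's covering trick \cite{Kaw}. Lemma \ref{lem:ab} is a smooth analogue of the Koll\'ar--Zhuang bound, with $\mu(d)$ in place of $c(d)$. The use of central characters in Lemma \ref{lem:rep} is in the spirit of Karpenko--Merkurjev \cite{KM}. Our examples combine the theta groups of \cite{Zar,CPS} with the Fermat hypersurfaces suggested by Esser in \cite{KZ}.

Section 2 contains seven lemmas. Section 3 proves the main theorem and constructs the examples. Section 4 derives the two corollaries.

\section{Seven Lemmas}

Throughout, $P$ is a finite $p$-group, and $v_p$ is extended to algebraic numbers. The \emph{kernel} of an action is the subgroup acting trivially.

Except in the first assertion of Lemma \ref{lem:lef} and in part (e) of the main theorem, $p$ is odd and the rings $K_P(-)$ and $R(P)$ are tensored with $\mathbb Z_{(p)}$. A \emph{$P$-manifold} is a closed oriented manifold of even dimension with a smooth orientation-preserving action. Since $|P|$ is odd, an orientable manifold with a $P$-action always has an invariant orientation. We fix a positive primitive root $k$ modulo $p^2$, so that
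\begin{equation}\label{eq:mu}
\mu(d)=\sum_{j=1}^dv_p(k^j-1).
\end{equation}
We use the following standard facts; see \cite{AS}.
\begin{enumerate}[label=(K\arabic*)]
\item The rings $R(H)$, for $H\subset P$, are local. By induction over cells, a class in $K_P(M)$ whose rank is everywhere prime to $p$ is therefore invertible.
\item The signature symbol of an oriented $P$-bundle of rank $2r$ is a Thom class, because on each fibre it is a Bott class times a virtual representation of dimension $\pm2^r$. So on a $P$-manifold every equivariant symbol is the signature symbol twisted by some $x\in K_P(M)$. We write $\ind_Px\in R(P)$ for its equivariant index and $\ind x$ for the dimension of $\ind_Px$.
\item An equivariant continuous map $h$ of $P$-manifolds has a Gysin map $h_!$, which preserves $\ind_P$ and satisfies the projection formula. Over an open set where $h$ is a smooth orientation-preserving covering, $h_!$ is the sum over the sheets.
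\item If $\dim M=2d$, there is a class $\rho\in K_P(M)$ of rank $k^{-d}$ with $\psi^k(\ind_Px)=\ind_P(\rho\,\psi^kx)$. To see this, embed $M$ in a complex representation and apply the Adams operation $\psi^k$ to the two Thom classes that define the topological index.
\end{enumerate}
If $M$ is connected with kernel $P_0$, the \emph{fibre} of $x\in K_P(M)$ is the virtual representation of $P_0$ obtained by restricting $x$ to any point.

\begin{lemma}\label{lem:lef}
Let $p$ be any prime, let $\chi$ be the character of the index of a $P$-equivariant elliptic operator over a closed $n$-manifold $M$, and let $g\in P$. Suppose that on each $C_P(g)$-orbit of components of $M^g$, all $C_P(g)$-equivariant elliptic operators have index of valuation at least $t$. Then
\[ v_p(\chi(g))\ge t-\frac n{p-1}. \]
If $p$ is odd, $g$ has order $p$, and $\chi=\ind_Px$ on a $P$-manifold of dimension $2d$, then $n$ may be replaced by $d$. If moreover $x$ has rank zero, it may be replaced by $d-1$.
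\end{lemma}

\begin{proof}
By the Atiyah--Segal formula, $\chi(g)$ is a sum over the orbits of components $F$ of terms $\ind\bigl(\sigma_F(g)/\lambda_{-1}(\mathcal N)(g)\bigr)$. Here $\sigma_F$ is the restricted symbol and $\mathcal N$ is the complexified normal bundle. For a line bundle $L$ and a $p$-power root of unity $\omega\ne1$ we have
\[ (1-\omega L)^{-1}=\sum_j\omega^j(1-\omega)^{-j-1}(L-1)^j,\qquad v_p(1-\omega)\le\frac1{p-1}. \]
By the splitting principle, $\lambda_{-1}(\mathcal N)(g)^{-1}$ is therefore a sum of terms $\gamma V$ of the following kind. The class $V$ is an integral polynomial in exterior powers of the eigenbundles of $\mathcal N$, so it is $C_P(g)$-equivariant. For some $j$, its Chern character lies in degrees $\ge2j$ and $v_p(\gamma)\ge-(\rk\mathcal N+j)/(p-1)$. Only $2j\le\dim F$ contributes, so $\rk\mathcal N+j\le n$. This proves the first assertion.

In the second situation the normal bundle has an invariant complex structure. By the Thom isomorphism one of the two factors of $\lambda_{-1}(\mathcal N)$ cancels, as in \cite[Section 2]{Get}. We may then take $\mathcal N$ to be the normal bundle itself, and $\rk\mathcal N+j\le d$. Equality requires $2j=\dim F$. Such a term depends on $x$ only through the factor $\sum_\omega\omega\rk(x|_F)_\omega$, where $(x|_F)_\omega$ is the $\omega$-eigenpart. If $\rk x=0$, this factor has valuation at least $1/(p-1)$.
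\end{proof}

An \emph{arrangement} on a $P$-manifold is a finite family of invariant closed orientable submanifolds of codimension two, in general position. We use the same letter for an arrangement and its union.

\begin{lemma}\label{lem:res}
Let $M$ be a connected effective $P$-manifold with an arrangement $E$. Let $Z\subset P$ be central of order $p$, and put $F=M^Z$.
\begin{enumerate}[label=(\roman*)]
\item There are a connected effective $P/Z$-manifold $\overline M$, an arrangement $\overline E$ on it, and an equivariant map $r:\overline M\to M/Z$. The map $r$ is a diffeomorphism over $(M-F)/Z$, and $\overline E=r^{-1}((E\cup F)/Z)$.
\item There is a $P$-manifold $M'$ with equivariant maps $b:M'\to M$ and $q:M'\to\overline M$ such that, away from $F$, the map $b$ is a diffeomorphism and $q$ is the quotient by $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an invariant connection for which the members of $E$ are totally geodesic. Such connections exist locally, and the condition survives partitions of unity and averaging. Its exponential map identifies a neighbourhood of a component $F_0$ of $F$ with a disc bundle in the normal bundle $\mathcal N$.

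Give $\mathcal N$ the complex structure in which a fixed generator of $Z$ has eigenvalues in the upper half plane. If $Z$ acts non-trivially on the normal plane of a member of $E$ at a point of $F_0$, then this member contains $F_0$ and corresponds to a complex hyperplane subbundle of $\mathcal N$. Any other member is transverse to $F_0$ and is pulled back from $F_0$.

Split off the lines normal to these hyperplanes, and decompose the rest of $\mathcal N$ into eigenbundles. This writes $\mathcal N=\mathrm{Fr}\times_\Gamma V$, where $\Gamma$ is a product of unitary groups containing $Z$ in its centre. The stabilizer of $F_0$ acts on the principal bundle $\mathrm{Fr}$, and the hyperplanes come from $\Gamma$-invariant coordinate hyperplanes of $V$.

Away from the origin, $V/Z$ is smooth and the images of these hyperplanes have simple normal crossings. Log resolution can be performed equivariantly for a connected group, without changing the locus where a pair already has simple normal crossings \cite{BM,Kol}. So there is a $\Gamma$-equivariant resolution $Y\to V/Z$, an isomorphism away from the origin, in which the preimages of the origin and of the hyperplanes form a simple normal crossings divisor. We may blow up the origin first, so that its preimage is a divisor. Since $\Gamma$ is connected, it preserves each component of this divisor.

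Replacing $\mathcal N/Z$ by $\mathrm{Fr}\times_\Gamma Y$ along each orbit of components gives $\overline M$. The arrangement $\overline E$ consists of the strict transforms of the members of $E$, together with the bundles associated with the divisors over the origin. For (ii), replace $\mathcal N$ by $\mathrm{Fr}\times_\Gamma Y'$, where $Y'$ is an equivariant resolution of the closure of $V-0$ in $V\times Y$, unchanged over $V-0$.
\end{proof}

\begin{lemma}\label{lem:desc}
Let $M$ be a connected $P$-manifold with kernel $P_0$, and let $N\supset P_0$ be normal in $P$. There is a connected $P$-manifold $M_N$ of the same dimension, with kernel $N$ and an equivariant map $M_N\to M/N$, such that the following hold for every $x\in K_P(M)$.
\begin{enumerate}[label=(\roman*)]
\item There is $x_N\in K_P(M_N)$ with $\ind_Px_N=\ind_Px$, whose fibre is induced from the fibre of $x$.
\item There is $y\in K_{P/N}(M_N)$ with $v_p(\ind y)\le2v_p(\ind x)$.
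\end{enumerate}
The manifold $M_N$ depends only on the action of $P/P_0$ and on $N/P_0$, and $M_{P_0}=M$.
\end{lemma}

\begin{proof}
By induction along a chief series, it is enough to prove (i) when $N/P_0$ has order $p$. Take $M_N=\overline M$ from Lemma \ref{lem:res}, applied to $P/P_0$. The class $u=b_!(1)\in K_{P/P_0}(M)$ has rank one, so it is invertible. By (K3), $x_N=q_!\,b^*(x/u)$ has the stated properties.

For (ii), put $v=v_p(\ind x)$, which we may assume finite. The class $x_N$ splits according to the $P$-orbits of irreducible characters of $N$. Choose a summand $x'$ with $v_p(\ind x')\le v$, belonging to the orbit of a character $\tau$. Some irreducible constituent $\varphi$ of $\ind_Px'$ has degree at most $p^v$, and it lies over $\tau$. Put $y=(x'\otimes\varphi^*)^N$. By Clifford's theorem,
\[ \ind y=\langle\varphi|_N,\tau\rangle\cdot\ind x'/\tau(1), \]
and $\langle\varphi|_N,\tau\rangle$ divides $\varphi(1)$.
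\end{proof}

The next two lemmas deal with abelian groups.

\begin{lemma}\label{lem:refl}
Let $A$ be an abelian $p$-group and $M$ a connected effective $A$-manifold. There are an abelian $p$-group $B$, a $G$-manifold $X$ for $G=A\times B$, an arrangement $X_1,\dots,X_r$ on $X$, and cyclic subgroups $C_i\subset G$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The group $C_i$ fixes $X_i$ and acts faithfully on its normal bundle. The stabilizer of $y\in X$ is the product of those $C_i$ for which $y\in X_i$.
\item There is an $A$-equivariant, $B$-invariant map $h:X\to M$ which is an orientation-preserving principal $B$-cover over a dense open set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\dim M=2d$. Apply Lemma \ref{lem:res}(i) repeatedly, starting from the empty arrangement. We get a manifold $\overline M$, an arrangement $E_1,\dots,E_m$, and a map $\overline M\to M/A$. This map identifies the complement of the $E_i$ with a dense open set over which $M$ is a principal $A$-cover, and sends the $E_i$ outside that set.

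Write $E_i$ as the transverse zero set of a section $\sigma_{i0}$ of a complex line bundle. Choose further sections $\sigma_{i1},\dots,\sigma_{id}$ of the same bundle, so that all the $\sigma_{ij}$ vanish transversely and their zero sets are in general position. For fixed $i$ they have no common zero. With $a=|A|$, put
\[ \widetilde M=\bigl\{(y,w)\in\overline M\times(\mathbb{CP}^d)^m:\ [w_{i0}^a:\dots:w_{id}^a]=[\sigma_{i0}(y):\dots:\sigma_{id}(y)]\text{ for all }i\bigr\}. \]
Locally, $\widetilde M$ is obtained by extracting $a$th roots of some complex coordinates of $\overline M$. So it is a closed oriented manifold. The group $B=((\mathbb Z/a)^{d+1}/(\mathbb Z/a))^m$ acts on it by multiplying the $w_{ij}$ by roots of unity. Property (i) holds for this action and the submanifolds $\{w_{ij}=0\}$.

Pull the $A$-cover back to the complement of these submanifolds. Its monodromy around each of them is an $a$th power, hence trivial. So it extends to a principal $A$-cover $X\to\widetilde M$, and the action of $G$ extends to $X$. The map to $M$ extends continuously, because $M\to M/A$ has finite fibres and a ball minus an arrangement is connected.

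Each stabilizer in $G$ maps isomorphically onto the corresponding stabilizer in $B$. Let the $X_i$ be the $G$-orbits of components of the preimages of the sets $\{w_{ij}=0\}$. Each component is fixed by a unique lift of the corresponding factor $\mathbb Z/a$. Since $G$ is abelian, this lift is constant along the orbit, and we call it $C_i$.
\end{proof}

\begin{lemma}\label{lem:ab}
Let $A$ be an abelian $p$-group, and let $M$ be a connected effective $A$-manifold of dimension $2d$ whose orbits have size at least $p^s$. Then $v_p(\ind x)\ge s-\mu(d)$ for all $x\in K_A(M)$.
\end{lemma}

\begin{proof}
Use the notation of Lemma \ref{lem:refl}, and write $I(\xi)=\dim(\ind_G\xi)^B$. The class $u=h_!(1)^B$ has rank one, and $\ind x=I(h^*(x/u))$. Also $[G:G_yB]\ge p^s$ for every $y\in X$.

For a set $J$ of indices put $X_J=\bigcap_{i\in J}X_i$ and $C_J=\prod_{i\in J}C_i$, with $X_\emptyset=X$. For $\xi\in K_G(X_J)$ and $g\in G$, let
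\[ \ch_g\xi=\sum_\omega\omega\,\ch\bigl((\xi|_{X_J^g})_\omega\bigr)\in H^*(X_J^g;\mathbb C). \]
Let $\F^m(X_J)$ be the ideal of classes such that every $\ch_g\xi$ lies in degrees $\ge2m$. This filtration is multiplicative. It is preserved by restriction, by $\psi^k$, by taking isotypic parts under $C_J$, and by the direct images $i_*$ from $X_{J\cup\{i\}}$ defined with complex Thom classes. We prove the following claim, whose case $J=\emptyset$, $m=0$ gives the lemma.

\smallskip
\emph{If $X_J$ has dimension $2e$ and $\xi\in\F^m(X_J)$ with $0\le m\le e$, then $v_p(I(\xi))\ge s-\mu(e-m)$.}
\smallskip

We induct on $j=e-m$. We may assume that $C_J$ acts on $\xi$ by a single character. If this character is non-trivial on $C_J\cap B$, then $I(\xi)=0$. Otherwise it extends to a character of $G/B$. Twisting by the inverse of the extension, we may assume that $C_J$ acts trivially on $\xi$.

Suppose $j=0$. For $g\notin C_J$ we have $\dim X_J^g<2e$, so $\ch_g\xi=0$ and the Lefschetz number of $g$ vanishes. Thus $\ind_G\xi$ is a multiple of the regular representation of $G/C_J$. So $I(\xi)$ is divisible by $[G:C_JB]\ge p^s$.

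Now let $j\ge1$. Call a class \emph{reduced} if $C_J$ acts trivially on it and, for each $i\notin J$, the group $C_i$ acts trivially on its restriction to $X_{J\cup\{i\}}$. We can write
\begin{equation}\label{eq:split}
\xi=\xi'+\sum_{i\notin J}i_*\eta_i,\qquad \xi'\in\F^m(X_J)\text{ reduced},\quad \eta_i\in\F^m(X_{J\cup\{i\}}).
\end{equation}
To do so, treat the indices $i$ one at a time. Let $\ell$ be the conormal line bundle of $X_i$, and split the restriction of $\xi$ to $X_{J\cup\{i\}}$ into $C_i$-isotypic parts $\xi_\alpha$. Choose $a_\alpha\ge0$ such that $C_i$ acts trivially on $\xi_\alpha\ell^{a_\alpha}$, and put
\[ \eta_i=\sum_\alpha\xi_\alpha(1+\ell+\dots+\ell^{a_\alpha-1}). \]
Since $i_*\eta_i$ restricts to $(1-\ell)\eta_i$, the class $\xi-i_*\eta_i$ restricts to $\sum\xi_\alpha\ell^{a_\alpha}$, as required. Conditions achieved earlier persist, because for $i'\ne i$ the group $C_{i'}$ acts trivially on $\ell$ over $X_i\cap X_{i'}$.

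By (K2), $I(i_*\eta)=I(w\eta)$ for a fixed class $w$ on $X_{J\cup\{i\}}$. So by induction, classes $i_*\eta$ with $\eta\in\F^m$ satisfy the bound $s-\mu(j-1)$. It remains to treat $\xi'$.

Each component of $X_J^g$ lies in some $X_{J'}$ with $J\subset J'$ and $g\in C_{J'}$. So for a reduced class, $\ch_g$ is just the restriction of the ordinary Chern character. It follows that $\psi^k\xi'-k^m\xi'\in\F^{m+1}$, and that reduced classes of rank zero lie in $\F^1$.

Apply (K4) to the $G/C_J$-manifold $X_J$. As $\psi^k$ preserves the dimension of $B$-invariants, we get $I(\xi')=I(\rho\,\psi^k\xi')$ with $\rho$ of rank $k^{-e}$. Decompose $\rho-k^{-e}=\rho'+\sum i_*\eta_i'$ as in \eqref{eq:split}, so that $\rho'\in\F^1$. Then
\[ (1-k^{-j})I(\xi')=I\bigl(k^{-e}(\psi^k\xi'-k^m\xi')+\rho'\psi^k\xi'\bigr)+\sum_iI\bigl(i_*(\eta_i'\,\psi^k\xi')\bigr). \]
By induction every term on the right has valuation at least $s-\mu(j-1)$. The claim follows from \eqref{eq:mu}.
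\end{proof}

In the last two lemmas, $M$ is a connected $P$-manifold of dimension $2d$ with kernel $P_0$, and $G=P/P_0$. We assume that some $x\in K_P(M)$ has index of finite valuation $v$, and put $\nu=2v+\mu(d)$. A \emph{section} of $G$ is a quotient of a subgroup.

\begin{lemma}\label{lem:rep}
Let $S$ be a section of $G$, and let $Z\subset S$ be central of order $p$. Then $S$ has an irreducible representation of degree at most $p^\nu$ which is non-trivial on $Z$.
\end{lemma}

\begin{proof}
Write $S=Q/N$ and $Z=N'/N$ with $P_0\subset N\subset N'\subset Q\subset P$. Regard $M$ as a $Q$-manifold, and form $M_1=M_N$ and $M_2=(M_1)_{N'}$. Lemma \ref{lem:desc} gives $y\in K_{S/Z}(M_2)$ with $v_p(\ind y)\le2v$. Part (i) of that lemma, applied to $1\in K_S(M_1)$, gives a class in $K_S(M_2)$ whose fibre is the regular representation of $Z$. Let $\theta$ be its isotypic part for a non-trivial character $\alpha$ of $Z$. Then $\theta$ has rank one.

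By the index theorem, $\phi(t)=\ind(y\theta^t)$ is a polynomial in $t$ of degree at most $d$. Let $T$ be the operator $(T\phi)(t)=\phi(kt)$. Then $\prod_{j=1}^d(T-k^j)$ kills $t,\dots,t^d$. So $\phi(0)\prod_{j=1}^d(1-k^j)$ is an integral combination of the values $\phi(k^i)$. By \eqref{eq:mu}, one of these values has valuation at most $\nu$. But $\phi(k^i)$ is the dimension of a virtual representation of $S$ on which $Z$ acts by $\alpha^{k^i}\ne1$. One of its irreducible constituents must have degree at most $p^\nu$.
\end{proof}

\begin{lemma}\label{lem:group}
If $\nu\ge1$, then $G$ has an abelian subgroup of index at most $p^{8\nu\log_2(4\nu)}$. If $v=0$ and $d<2(p-1)$, it has one of index at most $p$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:rep}, every section of $G$ with cyclic centre has a faithful irreducible representation of degree $p^a$ with $a\le\nu$. This representation is monomial, and the $p$-subgroups of the symmetric group on $p^a$ letters have derived length at most $a$. So such a section has derived length at most $\nu+1$. The same then holds for $G$, since the image of any irreducible representation has cyclic centre.

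Next let $S$ be a metabelian section with cyclic centre. We recall why its faithful irreducible representations all have the same degree. Let $A$ be a maximal abelian subgroup containing $[S,S]$, and let $\lambda$ be a character of $A$ occurring in such a representation. If $g$ fixes $\lambda$, then $[g,A]\subset\ker\lambda$. As $S/A$ is abelian, $[g,A]$ is normal in $S$, so it is trivial and $g\in A$. The representation is therefore induced from $\lambda$ and has degree $[S:A]$. By the first paragraph this degree is at most $p^\nu$.

It follows that all irreducible representations of all metabelian sections have degree at most $p^\nu$. Isaacs and Passman proved that a $p$-group with this property has an abelian subgroup of index at most $p^{4\nu}$; see \cite{IP} and \cite[Theorem 12.26]{Is1}. We deduce:
\begin{equation}\label{eq:dl}
\text{a section of derived length $l\ge1$ has an abelian subgroup of index at most $p^{4\nu(l-1)}$.}
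\end{equation}
Indeed, divide by the last non-trivial derived subgroup and use induction. The preimage of an abelian subgroup of the quotient is metabelian.

In particular $G$ has an abelian subgroup of index at most $p^{4\nu^2}$. By the Chermak--Delgado theorem \cite[Theorem 1.41]{Is2}, it has a normal abelian subgroup of index at most $p^{8\nu^2}$. The quotient has nilpotency class less than $8\nu^2$. The $i$th derived subgroup lies in the $2^i$th term of the lower central series, so this quotient has derived length at most $\lceil\log_2(8\nu^2)\rceil\le2\log_2(4\nu)$. A second application of \eqref{eq:dl} proves the first assertion.

Now let $v=0$ and $d<2(p-1)$, so that $\nu\le1$. We may assume that $G$ is not abelian. Suppose that $Z(G)\cap[G,G]$ contains a subgroup $C\cong(\mathbb Z/p)^2$. As in Lemma \ref{lem:rep}, the manifold obtained by descending along $C$ carries a $G/C$-equivariant class $y$ of index prime to $p$. It also carries $G$-equivariant classes $\theta_1,\theta_2$ of rank one, on which $C$ acts by a basis of its characters.

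The polynomial $\phi(t_1,t_2)=\ind(y\theta_1^{t_1}\theta_2^{t_2})$ has total degree at most $d$. It is divisible by $p$ unless $t_1\equiv t_2\equiv0\pmod p$, because $C$ acts trivially in every one-dimensional representation. So its mixed finite difference of order $(p-1,p-1)$ at the origin is congruent to $\phi(0,0)$, and hence is non-zero. This contradicts $d<2(p-1)$.

Thus $Z(G)\cap[G,G]$ has a unique subgroup $Z$ of order $p$. Lemma \ref{lem:rep} gives an irreducible representation $V$ of degree at most $p$ which is non-trivial on $Z$. The normal subgroup $\ker V\cap[G,G]$ meets the centre trivially, so it is trivial. Since $V$ is monomial, some subgroup $A$ of index at most $p$ acts diagonally on it. Then $[A,A]\subset\ker V\cap[G,G]=1$.
\end{proof}

\section{Main Theorem}

\begin{theorem}\label{thm:main}
\mainstatement
\end{theorem}

\begin{proof}
We begin with two reductions.

In (a)--(d) we may assume that $M$ is a $P$-manifold of dimension $2d$ and that $\ind D=\ind x$ with $x\in K_P(M)$. If $M$ is not orientable, pass to its orientation cover, which doubles indices and does not shrink orbits. If $n$ is odd, multiply by a circle carrying the trivial action and an operator of index one. In that case $x$ vanishes on $M\times\{\mathrm{pt}\}$, so its fibre on every component is zero.

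We may also assume that $M$ is connected. An orbit of $p^a$ components contributes $p^a$ times the index on one component, and the orbits of the stabilizer of that component have size at least $p^{s-a}$. Each asserted bound follows from the bound for these stabilizers.

\smallskip
\emph{(a) and (b).} We show, by lexicographic induction on $(d,|P|)$, that if all orbits have size at least $p^s$, then
\begin{equation}\label{eq:ind}
2v_p(\ind x)\ge s-f(d).
\end{equation}
This is clear for trivial $P$. Put $\chi=\ind_Px$, and let $P_0$ be the kernel.

Suppose $Z$ is a central subgroup of order $p$ in a subgroup $H\subset P$ of index $p^a$. Apply Lemma \ref{lem:desc}(i) to $H$ and $N=Z(P_0\cap H)$, and take $Z$-invariants. This exhibits $\chi^Z$ as an index on an $H/Z$-manifold of dimension $2d$, whose orbits have size at least $p^{s-a-1}$. By induction,
\begin{equation}\label{eq:quot}
2v_p(p\dim\chi^Z)\ge s+1-a-f(d).
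\end{equation}

Suppose first that some central subgroup $Z\subset P$ of order $p$ acts non-trivially. Then
\[ \chi(1)=p\dim\chi^Z-\sum_{1\ne z\in Z}\chi(z). \]
The first term satisfies \eqref{eq:ind}, by \eqref{eq:quot} with $a=0$. The components of $M^Z$ are orientable, of even dimension at most $2(d-1)$. By induction and Lemma \ref{lem:lef}, each $\chi(z)$ has valuation at least
\[ t-\frac d{p-1},\qquad\text{where }t=\Bigl\lceil\frac{s-f(d-1)}2\Bigr\rceil. \]
The sum of the $\chi(z)$ is rational, so its valuation is at least $t-c(d)$. Since $f(d)=f(d-1)+2c(d)$, this proves \eqref{eq:ind}.

Suppose next that the group $Z$ of all central elements of order dividing $p$ acts trivially. We may assume that it acts on $x$ by a single character $\alpha$. If $\alpha$ has a non-trivial kernel, we divide by it and use induction. So let $\alpha$ be faithful, in which case $|Z|=p$. If $P$ is cyclic, twisting $x$ by a character of $P$ makes $\alpha$ trivial, and again we use induction.

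Otherwise $P$ has a normal subgroup isomorphic to $(\mathbb Z/p)^2$ \cite[Theorem 5.4.10]{Gor}. This subgroup has the form $Z\times Z'$ and is not central. Its centralizer $H$ has index $p$, and $P/H$ permutes cyclically the $p$ extensions of $\alpha$ to $Z\times Z'$. Hence $\chi(1)=p\dim\chi^{Z'}$. Now \eqref{eq:quot}, with $a=1$, gives \eqref{eq:ind}.

If $d=p-1$ and $x$ has zero fibre, the same induction gives $2v_p(\ind x)\ge s$. Indeed, every class to which we apply the inductive hypothesis in dimension $2d$ again has zero fibre. The rank-zero case of Lemma \ref{lem:lef} replaces $c(d)$ by $c(d-1)=0$, and $f(d-1)=0$. This covers the case $n=2p-3$ of (a); for smaller $n$ we have $f(d)=0$. Applied to $x\cdot(W-\rk W)$, it gives (b).

\smallskip
\emph{(c) and (d).} We may assume that $v$ is finite. If $\nu=0$, which can happen after passing to a component, then $s=0$ by (a). Otherwise let $A\subset P/P_0$ be the abelian subgroup given by Lemma \ref{lem:group}. By Lemma \ref{lem:desc}(ii) with $N=P_0$, some class in $K_A(M)$ has index of valuation at most $2v$. By Lemma \ref{lem:ab}, $A$ has an orbit of size at most $p^{2v+\mu(d)}=p^\nu$. Therefore
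\[ p^s\le p^\nu\,[P/P_0:A], \]
and the two bounds of Lemma \ref{lem:group} give (c) and (d).

\smallskip
\emph{(e).} We induct on $(n,|P|)$, with $M$ connected and $\chi$ the character of the equivariant index. If the kernel $P_0$ is central, put $A=P_0$. Otherwise choose a non-central $g\in P_0$ with $[g,P]\subset P_0\cap Z(P)$, and let $A$ be generated by $g$ and $P_0\cap Z(P)$. In both cases $A$ is abelian and normal, and it acts trivially on $M$.

Split the symbol according to the $P$-orbits of characters $\lambda$ of $A$. If the orbit of $\lambda$ has size $p^a>1$, its summand has index $p^a$ times an index equivariant for the stabilizer of $\lambda$, and induction applies. If $\lambda$ is invariant but not faithful, we divide by its kernel. So we may assume that $A$ acts by one faithful invariant character $\lambda$. Then $A$ is central, so $A=P_0$.

Now $\chi(g)\chi(g^{-1})$ depends only on the conjugacy class of $gP_0$ in $P/P_0$, and
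\[ \chi(1)^2+\sum_{gP_0\ne P_0}\chi(g)\chi(g^{-1})=|P/P_0|\,\langle\chi,\chi\rangle\equiv0\pmod{p^s}. \]
Let $g\notin P_0$ with $\chi(g)\ne0$. Since $\lambda$ is faithful, $g$ is not conjugate to any other element of $gP_0$. So the class of $gP_0$ has $p^a=[P:C_P(g)]$ elements. The orbits of $C_P(g)$ on $M^g$ have size at least $p^{s-a}$, and $\dim M^g<n$. By induction and Lemma \ref{lem:lef},
\[ v_p\bigl(p^a\chi(g)\chi(g^{-1})\bigr)\ge s-\frac{n(n-1)}{p-1}-\frac{2n}{p-1}=s-\frac{n(n+1)}{p-1}. \]
The same bound therefore holds for $\chi(1)^2$.
\end{proof}

The logarithm in (c) enters only through the derived length. By \eqref{eq:dl}, the same proof gives the linear bound $s\le(4l-3)\nu$ for groups of derived length $l\ge1$.

\begin{theorem}\label{thm:sharp}
Let $p$ be odd and $c,v\ge0$. There is an example as in Theorem \ref{thm:main} with $v_p(\ind D)=v$ and $s\ge 2v+2c+v_p(c!)$ in every even dimension $n\ge2c(p-1)+2$. If $v=0$, there is also one in dimension $2c(p-1)$.
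\end{theorem}

\begin{proof}
Let $\zeta=e^{2\pi i/p}$. Let $H\subset GL_p(\mathbb C)$ be the Heisenberg group of order $p^3$ and exponent $p$, generated by the cyclic shift and $\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1})$. It acts faithfully, through the coordinates $x_i$, on the Fano hypersurface
\[ Y=\{x_1^p+\dots+x_p^p+w^p=0\}\subset\mathbb{CP}^p. \]
An eigenvector of a non-central element is proportional either to a basis vector or to a vector whose entries are $p$th roots of unity. In both cases $\sum x_i^p\ne0$. So a point fixed by a non-central element has $w\ne0$ and is not fixed by the centre. Every subgroup of order $p^2$ contains the centre, so all stabilizers have order at most $p$.

Let $\Sigma$ be a Sylow $p$-subgroup of the symmetric group on $c$ letters. The group $P=H\wr\Sigma$, of order $p^{3c+v_p(c!)}$, acts faithfully on $Y^c$. Let $A\subset P$ be abelian, and consider an orbit of $A$ on the factors, of size $m$. An element of $A$ that preserves one of these factors preserves them all, and its action on them is determined by its action on that one.

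If $A$ fixes a point of $Y^c$, its image in $H\wr S_m$ therefore has order at most $pm\le p^m$. Hence $|A|\le p^c$. For arbitrary abelian $A$, the same argument bounds the image by $p^2m\le p^{2m}$, so that
\begin{equation}\label{eq:wr}
[P:A]\ge p^{c+v_p(c!)}.
\end{equation}

By Reichstein--Youssin \cite{RY}, a sequence of equivariant blow-ups of $Y^c$ gives a smooth projective variety $M$ on which all stabilizers are abelian. Its orbits then have size at least $p^{2c+v_p(c!)}$. Its real dimension is $2c(p-1)$, and its Dolbeault operator has index $\chi(M,\mathcal O_M)=1$.

For general $v$, take an elliptic curve with a line bundle $L$ of degree $p^v$. The finite theta group of $L$, of order $p^{3v}$, acts on $L$. On the curve it acts by translation by the $p^v$-torsion points, so all its orbits have size $p^{2v}$. The Dolbeault operator twisted by $L$ has index $p^v$. Take the product of this example with $M$, and with as many copies of $\mathbb{CP}^1$ as needed, carrying the trivial action.
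\end{proof}

\section{Consequences}

\begin{corollary}\label{cor:bir}
Let $p$ be odd, let $X$ be a rationally connected complex variety of dimension $d\ge p-1$, and put $\mu=\mu(d)$. Every finite $p$-subgroup of $\mathrm{Bir}(X)$ has an abelian subgroup of index at most $p^{8\mu\log_2(4\mu)}$, and of index at most $p$ if $d<2(p-1)$. For suitable $X$, no bound smaller than $p^\mu$ holds.
\end{corollary}

\begin{proof}
A finite subgroup of $\mathrm{Bir}(X)$ acts faithfully and biregularly on a smooth projective model of $X$. This model is rationally connected, so its Dolbeault operator has index one. Apply Lemma \ref{lem:group} with $v=0$. For the last statement, take $X=Y^c\times\mathbb{CP}^{d-c(p-1)}$ with $c=c(d)$, and use \eqref{eq:wr}.
\end{proof}

\begin{corollary}\label{cor:jordan}
If a closed connected oriented manifold $M$ has a non-zero Pontryagin number, then $\mathrm{Diff}(M)$ is Jordan.
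\end{corollary}

\begin{proof}
Let $n=\dim M$. Pontryagin numbers are rational combinations of indices of the signature operator twisted by products of exterior powers of $T_{\mathbb C}M$. So one of these operators has an index $N\ne0$. It is equivariant for any finite group of orientation-preserving diffeomorphisms, once an invariant metric is chosen.

Let $P$ be a $p$-group of such diffeomorphisms. By Theorem \ref{thm:main}(e), it has a point stabilizer of index at most $p^{s_p}$, where
\[ s_p=2v_p(N)+\Bigl\lfloor\frac{n(n+1)}{p-1}\Bigr\rfloor. \]
This stabilizer acts faithfully on the tangent space. The complexified representation is monomial, so the stabilizer has an abelian subgroup of index at most $p^{v_p(n!)}$. Since $s_p=0$ for all large $p$, every finite nilpotent group of orientation-preserving diffeomorphisms has an abelian subgroup of index at most $n!\prod_pp^{s_p}$.

Finally, Csik\'os, Pyber and Szab\'o \cite[Theorem 1.3]{CPS} proved that every finite group acting effectively on $M$ has a nilpotent normal subgroup of index bounded in terms of $M$. Its orientation-preserving part has index at most two in it, and the corollary follows.
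\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators I, III}, and M. F. Atiyah and G. B. Segal, \emph{The index of elliptic operators II}, Ann. of Math. \textbf{87} (1968), 484--604.

\bibitem{Ber} D. Bergh, \emph{Functorial destackification of tame stacks with abelian stabilisers}, Compos. Math. \textbf{153} (2017), 1257--1315.

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Resolution except for minimal singularities I}, Adv. Math. \textbf{231} (2012), 3022--3053.

\bibitem{Bir} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem{CPS} B. Csik\'os, L. Pyber and E. Szab\'o, \emph{Finite subgroups of the homeomorphism group of a compact topological manifold are almost nilpotent}, arXiv:2204.13375.

\bibitem{tD} T. tom Dieck, \emph{Actions of finite abelian $p$-groups without stationary points}, Topology \textbf{9} (1970), 359--366.

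\bibitem{Get} K. Gettig, \emph{On $p$-group actions and index divisibilities}, arXiv:2611.28449.

\bibitem{Gor} D. Gorenstein, \emph{Finite Groups}, 2nd ed., Chelsea, 1980.

\bibitem{H1} O. Haution, \emph{Fixed point theorems involving numerical invariants}, Compos. Math. \textbf{155} (2019), 260--288.

\bibitem{H2} O. Haution, \emph{Essential $p$-dimension and Chern numbers}, arXiv:2608.08877.

\bibitem{Is1} I. M. Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, 1976.

\bibitem{Is2} I. M. Isaacs, \emph{Finite Group Theory}, Amer. Math. Soc., 2008.

\bibitem{IP} I. M. Isaacs and D. S. Passman, \emph{A characterization of groups in terms of the degrees of their characters}, Pacific J. Math. \textbf{15} (1965), 877--903.

\bibitem{KM} N. Karpenko and A. Merkurjev, \emph{Essential dimension of finite $p$-groups}, Invent. Math. \textbf{172} (2008), 491--508.

\bibitem{Kaw} Y. Kawamata, \emph{Characterization of abelian varieties}, Compos. Math. \textbf{43} (1981), 253--276.

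\bibitem{Kol} J. Koll\'ar, \emph{Lectures on Resolution of Singularities}, Princeton Univ. Press, 2007.

\bibitem{KZ} J. Koll\'ar and Z. Zhuang, \emph{Essential dimension of isogenies}, arXiv:2402.15362.

\bibitem{Mun} I. Mundet i Riera, \emph{Finite group actions on homology spheres and manifolds with nonzero Euler characteristic}, arXiv:1403.0383.

\bibitem{MS} I. Mundet i Riera and C. S\'aez-Calvo, \emph{Which finite groups act smoothly on a given $4$-manifold?}, arXiv:1901.04223.

\bibitem{PS} Yu. Prokhorov and C. Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. \textbf{138} (2016), 403--418.

\bibitem{RY} Z. Reichstein and B. Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, Canad. J. Math. \textbf{52} (2000), 1018--1056.

\bibitem{Zar} Yu. G. Zarhin, \emph{Theta groups and products of abelian and rational varieties}, Proc. Edinb. Math. Soc. \textbf{57} (2014), 299--304.

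\end{thebibliography}

\end{document}
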